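\documentclass[preprint,a4paper,11pt]{elsarticle}
\usepackage{fullpage}
\usepackage{mathtools,amsmath,amssymb}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newcommand{\Order}{\mathrm{O}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newdefinition{observation}[theorem]{Observation}
\newdefinition{claim}[theorem]{Claim}
\newproof{proof}{Proof}
\newcommand{\localqed}{\hfill$\diamond$}

\begin{document}
\journal{arXiv}

\title{Longest Common Subsequence in Sublinear Space without Recursion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kiyomi, Horiyama, and Otachi showed that $\Order(n^{3})$ time and
$\Order(n \log^{1.5} n / 2^{\sqrt{\log n}})$ bits of space suffice to find
the length of a longest common subsequence of two strings of length $n$.
We give a short proof that replaces their recursion by a counting argument.
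It also lowers the space to $\Order(n^{3/4} \log n)$ bits.
\end{abstract}

\begin{keyword}
longest common subsequence, space-efficient algorithm, noncrossing paths
\end{keyword}

\maketitle

\section{Introduction}

A string is a \emph{common subsequence} of strings $S$ and $T$ if its symbols occur in order,
not necessarily consecutively, in each of them.
For instance, ``stone'' and ``notes'' have the common subsequence ``te'' and no longer one.
For two strings of length $n$, textbook dynamic programming finds the length of a
\emph{longest common subsequence} in $\Order(n^{2})$ time and
$\Order(n \log n)$ bits~\cite{WagnerF74,Hirschberg75}.
Kiyomi, Horiyama, and Otachi~\cite{KiyomiHO21} were the first to reach sublinear space
in polynomial time, with an algorithm that takes $\Order(n^{3})$ time and
$\Order(n \log^{1.5} n / 2^{\sqrt{\log n}})$ bits.
It is a recursion in the style of Savitch~\cite{Savitch70} and Barnes et al.~\cite{BarnesBRS98}:
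it tries every block of columns in which an optimal path may cross the middle row of the grid,
solves the upper half, and encodes the answer as new edge weights for the lower half.
The proof justifies this reweighting and then balances the degree of the recursion tree against its depth.
Chmel et al.~\cite{ChmelDKMR26} carried the recursion over to catalytic space, and
Matsumoto and Kiyomi~\cite{MatsumotoK26} adapted it to longest increasing subsequences.
Both lead to space bounds of the same form $n/2^{\Theta(\sqrt{\log n})}$ for our problem.

This note proves the theorem of \cite{KiyomiHO21} with no recursion and no reweighting.
The algorithm is three nested loops around an ordinary dynamic program.
Its analysis rests on one fact: an entrywise increasing sequence of distinct vectors
in $\{0,\dots,k\}^{k}$ has at most $k^{2}+1$ terms.
The resulting space bound is smaller, and it answers the question, left open in \cite{KiyomiHO21},
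of whether $\Order(n^{1-\varepsilon})$ bits suffice in polynomial time.

\begin{theorem}
\label{thm:main}
There is a deterministic $\Order(n^{3})$-time algorithm that finds the length of a longest common
subsequence of two strings of length $n$ using $\Order(n^{3/4} \log n)$ bits of space,
and hence using $\Order\bigl(\frac{n \log^{1.5} n}{2^{\sqrt{\log n}}}\bigr)$ bits.
\end{theorem}

Two ingredients are borrowed.
Grouping the columns into blocks and running the dynamic program in thin strips come from \cite{KiyomiHO21}.
That optimal paths in a grid can be uncrossed is classical~\cite{FuchsKU77,ApostolicoALM90}.
The closest uses of uncrossing that we know are the path sketches of Blelloch et al.~\cite{BlellochFGGS16},
from which optimal alignments are recomputed in order to save memory writes,
and the $\Order(n^{\varepsilon})$-space algorithm of Chakraborty and Tewari~\cite{ChakrabortyT17}
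for reachability in layered planar graphs.
The proof below does not depend on any cited result.

\section{The algorithm}

As in \cite{KiyomiHO21}, we work on a RAM with read-only input and count only the working memory.
A \emph{word} has $\Theta(\log n)$ bits.
An operation on words, or a comparison of two input symbols, takes constant time.
Logarithms are binary.

Let $S = s_{1} \cdots s_{n}$ and $T = t_{1} \cdots t_{n}$.
Put $g(i,j) = 1$ if $s_{i} = t_{j}$, and $g(i,j) = 0$ otherwise.
For $0 \le i, j \le n$, a \emph{path} to the point $(i,j)$, in row $i$ and column $j$,
is a sequence $p$ of integers
\[
  0 = p_{0} \le p_{1} \le \dots \le p_{i} = j.
\]
It visits the points $(\ell, p_{\ell})$, one in each row.
Its step into row $\ell$ earns $g(\ell, p_{\ell})$ if $p_{\ell-1} < p_{\ell}$, and earns $0$ otherwise.
The \emph{weight} $w(p)$ is the total earned.

The steps that earn $1$ match symbols at strictly increasing positions of both strings.
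Conversely, every such matching is earned by a path,
namely the one that jumps to the matched column in each matched row and otherwise stays in its column.
This gives a form of the usual path formulation.

\begin{observation}[Folklore]
\label{obs:lcs}
The maximum weight of a path ending in row $n$ is
the length of a longest common subsequence of $S$ and $T$.
\end{observation}

We write $\wedge$ and $\vee$ for the entrywise minimum and maximum.
If $p$ and $q$ are paths ending in the same row, then so are $p \wedge q$ and $p \vee q$, and
\begin{equation}
  \label{eq:uncross}
  w(p \wedge q) + w(p \vee q) \ge w(p) + w(q).
\end{equation}
To see this, let $a \to b$ and $a' \to b'$ be the steps of $p$ and $q$ into some row.
The new paths take the same two steps unless, up to symmetry, $a < a' \le b' < b$.
In that case they take $a \to b'$ and $a' \to b$.
These steps enter the same two points as before, and both move strictly to the right,
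so they earn at least as much.

The idea of the algorithm is as follows.
We cannot afford to store the optimal weights for a whole row.
We store instead a rough description, called a \emph{route}, of an optimal path to each point of the row,
and recompute the weights from the routes.
By~\eqref{eq:uncross}, a few routes serve all the points.

Theorem~\ref{thm:main} is the case $k = \lceil n^{1/4} \rceil$ of the next lemma.
(Its second space bound follows from the first because $2^{\sqrt{\log n}} \le n^{1/4}$ for $n \ge 2^{16}$.)

\begin{lemma}
\label{lem:main}
For every integer $k$ with $1 \le k \le n$, the maximum weight of a path ending in row $n$
can be found in $\Order(k^{4} n^{2})$ time using $\Order(k^{3} + n/k)$ words.
\end{lemma}
\begin{proof}
We may assume that $n = kB$ for an integer $B$,
by pretending that both strings end with fewer than $k$ extra symbols that match nothing.
For $0 \le h \le k$, \emph{block} $h$ consists of the columns $j$ with $\lfloor j/B \rfloor = h$.
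The \emph{route} of a path $p$ ending in row $cB$ lists the blocks that it visits in rows $B, 2B, \dots, cB$:
\[
  \rho(p) = \bigl( \lfloor p_{B}/B \rfloor, \lfloor p_{2B}/B \rfloor, \dots, \lfloor p_{cB}/B \rfloor \bigr)
  \in \{0,\dots,k\}^{c}.
\]
Call $p$ \emph{best} if, among the paths to its endpoint, it has the maximum weight and,
subject to this, the lexicographically largest route.
For $0 \le c \le k$, let $R_{c}$ be the set of routes of best paths ending in row $cB$.
Thus $R_{0}$ contains only the empty route.

\begin{claim}
\label{clm:few}
$|R_{c}| \le k^{2} + 1$.
\end{claim}
\begin{proof}
Let $p$ and $q$ be best paths ending in row $cB$, with $p_{cB} \le q_{cB}$.
Then $p \wedge q$ ends where $p$ does, and $p \vee q$ ends where $q$ does.
Since $p$ is best, $w(p \wedge q) \le w(p)$, and so $w(p \vee q) \ge w(q)$ by~\eqref{eq:uncross}.
Since $q$ is best, the route $\rho(p \vee q) = \rho(p) \vee \rho(q)$
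cannot be lexicographically larger than $\rho(q)$.
Hence $\rho(p) \le \rho(q)$ in every entry.
It follows that distinct routes in $R_{c}$ have distinct sums of entries,
and these sums lie in $\{0,\dots,k^{2}\}$.
\localqed
\end{proof}

For $1 \le c \le k$ and $r \in \{0,\dots,k\}^{c}$, let $f_{r}(j)$ be the maximum weight of a path
to $(cB, j)$ with route $r$, or $-\infty$ if there is no such path.

\begin{claim}
\label{clm:evaluate}
Given $r$, the values $f_{r}(j)$ for all $j$ in block $r_{c}$
can be computed in $\Order(n^{2})$ time using $\Order(B)$ further words.
\end{claim}
\begin{proof}
For $d = 1,\dots,c$, forbid the points of row $dB$ outside block $r_{d}$.
Let $F(i,j)$ be the maximum weight of a path to $(i,j)$ that visits no forbidden point,
so that $f_{r}(j) = F(cB, j)$, and let $M(i,j) = \max_{a \le j} F(i,a)$.
We have $F(0,0) = 0$, and $F = -\infty$ on the rest of row $0$ and at the forbidden points.
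At every other point, the last step either stays in its column or moves right, so
\[
  F(i,j) = \max\{ F(i-1,j),\ M(i-1,j-1) + g(i,j) \}.
\]
At all points, $M(i,j) = \max\{ F(i,j),\ M(i,j-1) \}$.
In both formulas the second term is omitted if $j = 0$.

For $d = 1,\dots,c$ in turn, fill in the strip of rows $(d-1)B, \dots, dB$ column by column,
each column from top to bottom, keeping only the two latest columns.
This takes $\Order(Bn)$ time and $\Order(B)$ words.
All that must be passed to the next strip is $F$ on row $dB$,
which takes at most $B$ words because it is $-\infty$ outside block $r_{d}$.
\localqed
\end{proof}

\paragraph{The algorithm}
We compute $R_{1}, \dots, R_{k}$ in this order (see Algorithm~\ref{alg:main}).
Let $c \ge 1$, let $j$ be a column in block $h$, and let $p$ be a best path to $(cB, j)$.
The part of $p$ up to row $(c-1)B$ is also best, since replacing it by a better one would improve $p$.
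Hence $\rho(p) = r \cdot h$ for some $r \in R_{c-1}$, where $r \cdot h$ denotes $r$ with $h$ appended.
So the weight and the route of $p$ are given by the lexicographically largest of the pairs
\[
  \bigl( f_{r \cdot h}(j),\ r \bigr), \qquad r \in R_{c-1}.
\]
We find these largest pairs for one block at a time.
Their routes form $R_{c}$, and the largest of their weights for $c = k$ is the answer.

\begin{algorithm}[htb]
  \caption{Computing the maximum weight of a path ending in row $n = kB$.}
  \label{alg:main}
  \begin{algorithmic}[1]
    \State $R_{0} \coloneqq \{\text{the empty route}\}$
    \For{$c = 1, \dots, k$}
      \State $R_{c} \coloneqq \emptyset$; \ $L \coloneqq 0$
      \For{$h = 0, \dots, k$}
        \For{$r \in R_{c-1}$}
          \State Compute $f_{r \cdot h}$ on block $h$ by Claim~\ref{clm:evaluate}. \label{line:evaluate}
          \State For each $j$ in block $h$, keep the largest pair $(f_{r \cdot h}(j), r)$ seen so far.
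            \label{line:compare}
        \EndFor
        \For{each kept pair $(x, r)$}
          \State $R_{c} \coloneqq R_{c} \cup \{r \cdot h\}$; \ $L \coloneqq \max\{L, x\}$; \ discard the pair.
            \label{line:insert}
        \EndFor
      \EndFor
      \State Discard $R_{c-1}$.
    \EndFor
    \State \Return $L$
  \end{algorithmic}
\end{algorithm}

\paragraph{Space consumption}
By Claim~\ref{clm:few}, the sets $R_{c-1}$ and $R_{c}$, stored as plain lists, take $\Order(k^{3})$ words.
At most $B$ pairs are kept at a time, each as a weight and a pointer into $R_{c-1}$.
Line~\ref{line:evaluate} uses another $\Order(B)$ words.
The total is $\Order(k^{3} + n/k)$.

\paragraph{Running time}
By Claim~\ref{clm:few}, lines~\ref{line:evaluate} and~\ref{line:compare} are executed
at most $k(k+1)(k^{2}+1)$ times, and they take $\Order(n^{2})$ time.
Line~\ref{line:insert} is executed $k(n+1)$ times and takes $\Order(k^{3})$ time, by scanning the list.
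The total is $\Order(k^{4} n^{2})$.
\qed
\end{proof}

\section{Concluding Remarks}

Storing routes in place of weights gives the theorem of \cite{KiyomiHO21} with room to spare.
The slack can be spent on time rather than space:
with $k = \lceil 2^{\sqrt{\log n}} \rceil$, Lemma~\ref{lem:main} meets their space bound
in $n^{2+\mathrm{o}(1)}$ time.

Two refinements, not needed for Theorem~\ref{thm:main}, reduce the space further.
First, in strip $d$ a path with route $r$ stays within blocks $r_{d-1}, \dots, r_{d}$, where $r_{0} = 0$,
and there is no such path unless $r$ is nondecreasing.
Claim~\ref{clm:evaluate} therefore needs to scan at most $2n$ columns over all strips,
which takes $\Order(Bn)$ time.
Second, $R_{c}$ is totally ordered entrywise, so the $d$th entry of its $m$th smallest route
is the $m$th smallest of all the $d$th entries.
It thus suffices to store, for each $d$ and $h$, the number of routes with $r_{d} = h$.
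These $\Order(k^{2})$ counters allow a route to be inserted, or the $m$th route to be read,
in $\Order(k^{2})$ time, and $m$ serves as the pointer.
Line~\ref{line:insert} then takes $\Order(k^{4})$ time.
With $k = \lceil n^{1/3} \rceil$, we obtain $\Order(k^{4} B n + k^{5} n) = \Order(n^{3})$ time
and $\Order(n^{2/3} \log n)$ bits.
We do not know whether $\Order(n^{\varepsilon})$ bits suffice in polynomial time for every $\varepsilon > 0$.

Finally, the proof of Lemma~\ref{lem:main} applies to any $g$ whose values are nonnegative integers
of $\Order(\log n)$ bits computable in constant time, with $g = 0$ on the padding.
Take $g(i,j) = 2$ if $s_{i} = t_{j}$, and $g(i,j) = 1$ otherwise.
An alignment with $x$ matches and $y$ substitutions has weight $2x + y$
and uses $2n - (2x + y)$ edit operations.
Hence all the bounds above also hold for the Levenshtein distance.

\end{document}
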